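# OPTIMAL CLASSIFICATION AT THE CRITICAL SMOOTHNESS

Claude

*Autonomous unpublished manuscript*

We consider binary classification in $[0,1]^d$ when the Bayes set has a boundary with $d-1$ bounded derivatives, or is a convex set in dimension three. These classes lie on the border of the Donsker regime. The bounds of Mammen and Tsybakov place their minimax excess risk between $n^{-1/2}$ and $n^{-1/2}\log n$. It is shown that for $d\ge3$ the exact order is $n^{-1/2}(\log n)^{3/4}$, for every finite margin exponent, and that empirical risk minimization attains it. If the regression function is bounded away from zero by $h\ge n^{-1/2}$, the exact order is $n^{-1/2}(\log(e/h))^{3/4}$. In the plane a logarithmic factor is also unavoidable, with an exponent between $1/2$ and $3/4$. The lower bounds use a signal that decays like the reciprocal of the distance to a random boundary, and a moment inequality for the intersection local time of two Gaussian surfaces.

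**1. Introduction and overview of results.** We observe $n$ independent copies of $(X,Y)\in[0,1]^d\times\{-1,1\}$, $d\ge2$. The law $\mu$ of $X$ has a density bounded by a fixed $B\ge1$. Write $\eta(X)=\mathbb E(Y|X)$. Given a class of sets $\mathcal G$, the model $\mathcal P$ consists of all such laws for which $\eta\ge0$ on some $G^*\in\mathcal G$ and $\eta\le0$ off $G^*$. The rule that predicts $1$ on $G$ has excess misclassification risk
$$\mathcal E(G)=\int_{G\triangle G^*}|\eta|\,d\mu .$$
For $\mathcal P'\subset\mathcal P$ let $R_n(\mathcal P')=\inf_{\hat G}\sup_{\mathcal P'}\mathbb E\,\mathcal E(\hat G)$. The infimum is over all estimators, which need not take values in $\mathcal G$. The two standard margin conditions define the submodels
$$\mathcal M_h=\{|\eta(X)|\ge h\text{ a.s.}\},\qquad \mathcal T_\alpha=\{\mathbb P(|\eta(X)|\le t)\le At^\alpha\text{ for all }t>0\},$$
where $0\le h\le1$, $0\le\alpha<\infty$, and $A\ge1$ is fixed. Thus $\mathcal M_0=\mathcal T_0=\mathcal P$.

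Throughout, $s:=d-1$, and $\mathcal G$ is one of the following classes.

EXAMPLE 1. The boundary fragments $G_f=\{(x,z)\in[0,1]^s\times[0,1]:z\le f(x)\}$, where $f:[0,1]^s\to[0,1]$ has weak partial derivatives of orders $1,\dots,s$ bounded by a fixed $H>0$. This is the Hölder class of smoothness $d-1$.

EXAMPLE 2. The nonempty compact convex subsets of $[0,1]^3$.

The rates in this problem depend on the exponent $\rho$ for which the bracketing entropy of $\mathcal G$ grows like $\delta^{-\rho}$. Optimal rates for $\rho<1$ are due to Mammen and Tsybakov (1999), Tsybakov (2004) and Massart and Nédélec (2006). For $\rho>1$ see Mammen and Tsybakov (1999) and Han (2021). Both examples have $\rho=1$. There the upper bound of Mammen and Tsybakov, who use a two-sample formulation, is $n^{-1/2}\log n$, while their lower bound is $n^{-1/2}$. To our knowledge it has remained open whether any logarithm is needed.

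Logarithms are known to occur in the supremum of the empirical process at $\rho=1$. Dudley (1982) showed this for planar lower layers and for convex sets in $\mathbf R^3$, and the exponent $3/4$ is familiar from the planar matching theorem of Leighton and Shor (1989). Such results do not bound $R_n$ from below. In $\mathcal P$ the sign of $\eta$ agrees everywhere with a member of $\mathcal G$, and an estimator may exploit this. Indeed, for noiseless labels the rate is $n^{-1/2}$.

We obtain the following results:

- For $d\ge3$ and every finite $\alpha$, the minimax rate over $\mathcal T_\alpha$ is $n^{-1/2}(\log n)^{3/4}$. So neither of the two classical bounds is sharp.
- For $d\ge3$ the rate over $\mathcal M_h$ is determined uniformly in $n$ and $h$. One estimator, which does not use $h$ or $\alpha$, attains all of these rates.
- For $d=2$ the minimax risk over $\mathcal T_\alpha$ is at least of order $n^{-1/2}(\log n)^{1/2}$. We do not determine the exact exponent in this case.

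The main contribution is the lower bound. The upper bound is a localized form of Talagrand's proof of the Leighton–Shor theorem. Below, $|\cdot|$ applied to a set is Lebesgue measure. Positive constants $c,C$ depend only on $d,H,B$ and may change at each occurrence.

**2. The empirical risk minimizer.** Let $\hat G_n$ be a measurably chosen maximizer of $\sum_iY_i1_G(X_i)$ over $G\in\mathcal G$. Equivalently, $\hat G_n$ minimizes the number of misclassified observations. Put
$$\Lambda(n,h):=1+\log\min(1/h,\sqrt n).$$

THEOREM 1. *For all $d\ge2$, $n\ge2$ and $h\in[0,1]$,*
$$\sup_{\mathcal M_h}\mathbb E\,\mathcal E(\hat G_n)\le Cn^{-1/2}\Lambda(n,h)^{3/4}.$$

Up to a constant, $\Lambda(n,h)$ counts the dyadic scales at which the position of the boundary can be in doubt. The entropy integral charges $n^{-1/2}$ for each of them. The exponent $3/4$ appears because the oscillations of a single boundary at the different scales must be square summable.

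**3. Optimality.** Set $\kappa=3/4$ if $d\ge3$ and $\kappa=1/2$ if $d=2$.

THEOREM 2. *The following bounds hold for all $n\ge2$, even if $X$ is known to be uniform.*

(a) $R_n(\mathcal M_h)\ge cn^{-1/2}\Lambda(n,h)^\kappa$ *for all $h\in[0,1]$.*

(b) $R_n(\mathcal T_\alpha)\ge c_\alpha n^{-1/2}(\log n)^\kappa$ *for every $\alpha\in[0,\infty)$, where $c_\alpha>0$ depends also on $\alpha$.*

Since $\mathcal T_\alpha\subset\mathcal M_0$, the two theorems give the exact orders.

COROLLARY 1. *In Example 1 with $d\ge3$, and in Example 2,*
$$R_n(\mathcal M_h)\asymp\frac{\Lambda(n,h)^{3/4}}{\sqrt n},\qquad R_n(\mathcal T_\alpha)\asymp\frac{(\log n)^{3/4}}{\sqrt n},$$
*and $\hat G_n$ attains both rates.*

The same order governs detection.

THEOREM 3. *Let $d\ge3$ and let $X$ be uniform. Consider testing $\eta=0$ against the laws in $\mathcal P$ with $\mathbb E|\eta(X)|\ge an^{-1/2}(\log n)^{3/4}$. For every $\delta\in(0,1)$ there are $a_1,a_2>0$ with the following properties for large $n$. If $a\ge a_2$, a test based on $\sup_{G\in\mathcal G}n^{-1}\sum_iY_i(2\cdot1_G(X_i)-1)$ has worst-case error probabilities that sum to at most $\delta$. If $a\le a_1$, this sum is at least $1-\delta$ for every test.*

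The idea behind Theorem 2 is as follows. The classical lower bound places a signal of size $\tau$ in a layer of thickness $1/(\tau\sqrt n)$ around the boundary, which yields $n^{-1/2}$ for every $\tau$. Superposing these layers gives a signal proportional to $1/t$, where $t$ is the signed vertical distance to the boundary. One might expect the strong inner layers to reveal the position of the weak outer ones. But $1/t$ is the kernel of the Hilbert transform, so its translates are formally orthogonal. The signals attached to two boundaries are therefore correlated only where the boundaries meet. It remains to find a random boundary whose independent copies rarely meet. This is supplied by the next result.

THEOREM 4. *Let $0<u\le1/e$ and $L=\log(1/u)$. Let $W,W'$ be independent centered stationary Gaussian fields on $\mathbf R^s$ with spectral density*
$$L^{-1}(1+|\omega|^2)^{-3s/2-1/L}. \tag{1}$$
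*Put $\Gamma=\sqrt L$ if $s\ge2$ and $\Gamma=L$ if $s=1$, and let $p_u(t)=u/(u^2+t^2)$. Then for all integers $m\ge1$,*
$$\mathbb E\Big(\int_{[0,1]^s}p_u(W(x)-W'(x))\,dx\Big)^m\le m!\,(C\Gamma)^m .$$

*Relation to earlier techniques.* Random paths with exponential intersection tails were constructed by Benjamini, Pemantle and Peres (1998) and used as priors for detection by Arias-Castro, Candès, Helgason and Zeitouni (2008). We pass from a second moment bound to a bound for estimation as in Banks et al. (2018). Bounding moments of local times through conditional variances is the method of local nondeterminism of Berman (1973) and Pitt (1978). Its usual form involves only the distance to the nearest conditioning point, and would lose a factor $L$ here. We also use the distance from that point to its own nearest neighbor, and then sum over trees.

**4. Proofs.** Write $\|g\|_{s,\infty}$ for the largest supremum norm of a weak derivative of $g$ of order at most $s$.

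PROOF OF THEOREM 1. We use two properties of $\mathcal G$.

(A) For $0<\delta\le1$, $\mathcal G$ is covered by $e^{C/\delta}$ brackets $[G^-,G^+]$ with $|G^+\setminus G^-|\le\delta$.

(B) There is a map $\Phi$ from $\mathcal G$ to $E=\{t\in\ell^2:\sum_ii^2t_i^2\le1\}$ with $|G\triangle G'|\le C\|\Phi(G)-\Phi(G')\|_2$.

Property (A) is the classical entropy bound of Kolmogorov and Tikhomirov in Example 1 and of Bronshtein in Example 2; see Dudley (1999), Chapter 8.

For (B) in Example 1, extend $f$ by a bounded linear operator to a function in the Sobolev space $H^s$ of a larger $s$-dimensional torus. List its real Fourier coefficients by increasing frequency. The $i$th frequency has length of order $i^{1/s}$, so a fixed multiple of this sequence lies in $E$. Since $|G_f\triangle G_{f'}|\le\|f-f'\|_2$, (B) follows.

In Example 2 we pass to parallel bodies, as is done in the proof of (A). Let $\bar G$ be the set of points within distance $100$ of $G$. Off $G'$, the map $y\mapsto y+100\,\nabla\mathrm{dist}(y,G')$ does not decrease distances, because $\mathrm{dist}(\cdot,G')$ is convex. It sends $G\setminus G'$ into $\bar G\setminus\bar G'$. Hence $|G\triangle G'|\le|\bar G\triangle\bar G'|$. Over the disc $|x|\le95$, the upper boundary of $\bar G$ is
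$$v_G(x)=\max_{(x',z')\in G}\Big(z'+\sqrt{100^2-|x-x'|^2}\Big).$$
This function is concave, and $v_G+C|x|^2$ is convex as a maximum of convex functions. So its derivatives up to order two are uniformly bounded.

A point of $\bar G\triangle\bar G'$ has norm between $98$ and $102$. If its largest coordinate in absolute value is the last one and is positive, then it lies between the graphs of $v_G$ and $v_{G'}$ over $|x|\le84$. The other five directions are analogous. Multiply the six boundary functions by a smooth cutoff that equals one on $|x|\le84$, and interleave their Fourier coefficients. This proves (B).

The ellipsoid theorem [Talagrand (2014), Section 4.1] states that $E$ has nested partitions $\mathcal A_k$, $k\ge0$, with at most $2^{2^k}$ cells, such that
$$\sup_{t\in E}\sum_k\big(2^k\operatorname{diam}A_k(t)\big)^2\le C,$$
where $A_k(t)$ is the cell containing $t$. Pull these partitions back to $\mathcal G$. Let $D_k(G)$ be the diameter of the cell of $G$ in the distance $\mu(\cdot\triangle\cdot)$. Then
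$$\sum_k(2^kD_k(G))^2\le C\qquad\text{for all }G\in\mathcal G. \tag{2}$$

Set $\nu(G)=n^{-1}\sum_iY_i1_G(X_i)-\mathbb E\,Y1_G(X)$ and $\mathcal G(\delta)=\{G\in\mathcal G:\mu(G\triangle G^*)\le\delta\}$. We claim that for $\delta>0$ and $\tau\ge1$,
$$\mathbb P\Big(\sup_{\mathcal G(\delta)}|\nu(G)-\nu(G^*)|>C\tau n^{-1/2}\log^{3/4}(e+\delta\sqrt n)\Big)\le Ce^{-\tau}. \tag{3}$$

We may assume $\delta\le1$. Take the brackets of size $n^{-1/2}$ from (A). Form a set $T$ by choosing one member of $\mathcal G(\delta)$ from each bracket that contains one. The number $N$ of observations in a given $G^+\setminus G^-$ satisfies $\mathbb Ee^N\le e^{2B\sqrt n}$. So with probability at least $1-e^{-\tau}$, all these numbers are at most $C\tau\sqrt n$. On this event $\nu$ varies by at most $C\tau n^{-1/2}$ within each bracket, and it suffices to consider $G\in T$.

Let $k_1=\lceil\log_2\sqrt n\rceil$ and $k_0=\min(k_1,\lfloor\log_2(1/\delta)\rfloor)$. Fix a representative in $T$ for each cell that meets $T$, and let $\pi_k(G)$ represent the cell of $G$ at level $k$. Consider the chain
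$$G^*,\ \pi_{k_0}(G),\ \dots,\ \pi_{k_1}(G),\ \pi_{k_1+1}(G):=G.$$
There are at most $e^{C2^k}$ possible links ending at level $k$. By Bernstein's inequality and a union bound, the following holds with probability at least $1-Ce^{-\tau}$. For all $k$, the increment of $\nu$ along each such link of length $D$ is at most $C\tau(\sqrt{2^kD/n}+2^k/n)$. On this event
$$|\nu(G)-\nu(G^*)|\le\frac{C\tau}{\sqrt n}\Big(1+\sum_{k=k_0}^{k_1}\sqrt{2^kD_k(G)}\Big)\le\frac{C\tau}{\sqrt n}(k_1-k_0+1)^{3/4}$$
by (2) and Hölder's inequality. This proves (3).

The definition of $\hat G_n$ gives $\mathcal E(\hat G_n)\le\nu(\hat G_n)-\nu(G^*)$. If $h\le n^{-1/2}$, integrate (3) with $\delta=1$. Otherwise let $r=n^{-1/2}\Lambda(n,h)^{3/4}$. If $2^jr<\mathcal E(\hat G_n)\le2^{j+1}r$ for some $j\ge0$, then $\hat G_n\in\mathcal G(\delta_j)$ with $\delta_j=2^{j+1}r/h$. Since $\log(e+\delta_j\sqrt n)\le C(j+1)\Lambda(n,h)$, (3) bounds the probability of this event by $C\exp(-c2^j/(j+1))$. Summing over $j$ yields $\mathbb E\,\mathcal E(\hat G_n)\le Cr$. $\square$

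PROOF OF THEOREM 4. For $0<\rho\le r\le\sqrt s$ define
$$\Psi(\rho,r)=\begin{cases}(\rho/r)^{s-1},&s\ge2,\\ (1+\log(r/\rho))^{-1/2},&s=1,\ \rho\ge u,\\ \rho/u,&s=1,\ \rho<u.\end{cases}$$
This function is nonincreasing in $r$, and
$$\gamma:=\sup_r\int_0^r\Psi(\rho,r)\frac{d\rho}\rho\le\frac{3\Gamma}{\sqrt L}. \tag{4}$$

*Step 1: Conditional variances.* Let $F\subset[0,1]^s$ be finite and nonempty, and let $x\notin F$. Let $p\in F$ be nearest to $x$, and put $\rho=|x-p|$. Let $r=r(p)$ be the distance from $p$ to $F\setminus\{p\}$, with $r=\sqrt s$ if $F=\{p\}$. Write $\sigma^2$ for the conditional variance of $W(x)$ given $W$ on $F$. We show that if $\rho\le r$, then
$$\min(1/\sigma,1/u)\le C\sqrt L\,\rho^{-s}\,\Psi(\rho,r). \tag{5}$$

Put $\|\theta\|_*^2=\int|\hat\theta(\omega)|^2(1+|\omega|^2)^{3s/2+1/L}d\omega$. Suppose $\theta\in C_c^\infty$ equals one at $x$ and vanishes on $F$. Then for arbitrary coefficients $c_q$,
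$$1=(2\pi)^{-s}\int\hat\theta(\omega)\Big(e^{i\omega\cdot x}-\sum_{q\in F}c_qe^{i\omega\cdot q}\Big)d\omega .$$
By (1) and the Cauchy–Schwarz inequality, $1/\sigma\le C\sqrt L\,\|\theta\|_*$.

Fix a smooth $\chi$ that is supported in the open unit ball and equals one on the ball of radius $1/2$. Every $q\in F\setminus\{p\}$ has $|x-q|\ge r/2$, because $r\le|p-x|+|x-q|\le2|x-q|$. So we may take
$$\theta(y)=\chi\big(2(y-x)/r\big)\Big(1+\frac{(y-x)\cdot(x-p)}{\rho^2}\Big).$$
Scaling gives $\|\theta\|_*\le C(r/\rho)\,r^{-s-1/L}$. If $r\ge u$, then $r^{-1/L}\le e$, and hence
$$1/\sigma\le C\sqrt L/(\rho r^{s-1}). \tag{6}$$
For $s\ge2$ this is (5). If $s\ge2$ and $r<u$, then (5) follows from $\rho r^{s-1}\le u$.

Now let $s=1$. For $\rho<u$, (5) is immediate. For $u\le\rho\le r<2\rho$ it follows from (6). In the remaining case put $J=\lfloor\log_2(r/\rho)\rfloor$ and $r_j=2^j\rho$, and take
$$\theta(y)=\frac1J\sum_{j=1}^J\chi\Big(\frac{y-p}{r_j}\Big)\frac{y-p}{x-p}.$$
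With $\theta_0(y)=y\chi(y)$ we have $|\hat\theta(\omega)|\le(J\rho)^{-1}\sum_jr_j^2|\hat\theta_0(r_j\omega)|$. Let $\beta(t)=\min(|t|,1/|t|)$. Since $\hat\theta_0$ decays rapidly and $r_j^{-1/L}\le e$,
$$|\omega|^{3/2+1/L}\,r_j^2\,|\hat\theta_0(r_j\omega)|\le C|\omega|^{-1/2}\beta(r_j\omega).$$
Moreover $\sum_j\beta(r_j\omega)\le C$ and $\int\beta(r_j\omega)\,d\omega/|\omega|=4$. Thus the range $|\omega|\ge1$ contributes at most $CJ/(J\rho)^2$ to $\|\theta\|_*^2$. The range $|\omega|<1$ contributes at most $C/(J\rho)^2$. So $\|\theta\|_*\le C/(\rho\sqrt J)$, which completes the proof of (5).

*Step 2: Ordering the points.* For distinct $x_1,\dots,x_m\in[0,1]^s$ put $\rho_1=\sqrt s$ and $\rho_i=\min_{j<i}|x_i-x_j|$. Let $\mathcal O$ be the set of tuples with $\rho_1\ge\dots\ge\rho_m$. Every tuple has a permutation in $\mathcal O$: repeatedly choose the point farthest from those already chosen. With $V=W-W'$, the moment in the theorem is therefore at most
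$$m!\int_{\mathcal O}\mathbb E\prod_{i=1}^mp_u(V(x_i))\,dx .$$

On $\mathcal O$ we have $|x_j-x_l|\ge\rho_{\max(j,l)}$ for $j\ne l$. So (5) applies to $x_i$ and $F_i=\{x_1,\dots,x_{i-1}\}$ for each $i\ge2$; denote the corresponding value of $r$ by $r_i$. The field $V$ has the law of $\sqrt2\,W$, while $p_u\le1/u$ and $\int p_u=\pi$. Hence the conditional mean of $p_u(V(x_i))$ given $V$ on $F_i$ is at most a constant times the left side of (5). Also $\operatorname{Var}W(x_1)\ge c/L$. Successive conditioning gives
$$\mathbb E\prod_{i=1}^mp_u(V(x_i))\le(C\sqrt L)^m\prod_{i=2}^m\rho_i^{-s}\Psi(\rho_i,r_i). \tag{7}$$

*Step 3: Summing over trees.* For $\rho\le\rho_{i-1}$,
$$\sum_{p\in F_i}\Psi(\rho,r(p))\le C\sum_{j<i}\Psi(\rho,\rho_j), \tag{8}$$
where $r(p)$ is computed within $F_i$. This is clear for $i=2$. For $i>2$, choose for $p=x_l$ a nearest neighbor $x_{l'}$ in $F_i$, and assign to $p$ the index $j=\max(l,l')$. Then $r(p)\ge\rho_j$. Each index is assigned at most $C$ times, because two points that both have $x_j$ as a nearest neighbor subtend an angle of at least $\pi/3$ at $x_j$. This proves (8).

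Integrate the last product in (7) over $\mathcal O$, in the order $x_m,\dots,x_1$. For $x_i$ use polar coordinates about its nearest point in $F_i$, and then apply (8). After each step the bound depends on the remaining points only through their $\rho_j$. The integral is thus at most $C^mI_m$, where
$$I_m=\int_{\rho_1>\rho_2>\dots>\rho_m>0}\ \prod_{i=2}^m\Big(\sum_{j<i}\Psi(\rho_i,\rho_j)\Big)\frac{d\rho_i}{\rho_i}.$$

Redefine $\Psi(\rho,r)=0$ for $\rho\ge r$. Then each sum may be taken over all $j\ne i$, and the integrand becomes symmetric in $\rho_2,\dots,\rho_m$. So $(m-1)!\,I_m$ equals its integral over $(0,\rho_1)^{m-1}$.

Expanding the product gives one term for each map $i\mapsto j(i)$. Maps with a cycle contribute zero. The others are the $m^{m-2}$ trees on $\{1,\dots,m\}$, rooted at $1$. Integrating from the leaves shows that each contributes at most $\gamma^{m-1}$. Hence
$$I_m\le\frac{m^{m-2}}{(m-1)!}\gamma^{m-1}\le e^m\gamma^{m-1},$$
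and the theorem follows from (4) and (7). $\square$

PROOF OF THEOREM 2. Let $X$ be uniform. There are a function $f_0$ with values in $[1/2,3/4]$ and a constant $b\in(0,1/8]$ such that $G_{f_0+g}\in\mathcal G$ whenever $\|g\|_{s,\infty}\le b$. In Example 1 take $f_0=1/2$ and $b=\min(H,1/8)$. In Example 2 take $f_0(x)=3/4-|x|^2/8$ and $b=1/8$, so that $f_0+g$ is concave.

Let $u\le u_0$, where $u_0\le1/e$ is a small constant chosen below. Let $L,\Gamma,W$ be as in Theorem 4.

*Step 1: An admissible random boundary.* By (1), each derivative of $W$ of order at most $s$ has variance at most
$$L^{-1}\int(1+|\omega|^2)^{-s/2-1/L}d\omega\le C.$$
We use the Lusin property of Sobolev functions [Calderón and Zygmund (1961), Liu (1977)] in the following form. For $v\in H^s(\mathbf R^s)$ and $t>0$ there is $\tilde v$ with
$$\|\tilde v\|_{s,\infty}\le Ct,\qquad|\{\tilde v\ne v\}|\le Ct^{-2}\|v\|_{H^s}^2 .$$
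(The function $\tilde v$ is the Whitney extension of $v$ from the set where the maximal functions of its derivatives are at most $t$.)

For $K\ge1$ let $\mathcal K$ be the set of functions on $\mathbf R^s$ that vanish outside $[0,1]^s$ and satisfy $\|g\|_{s,\infty}\le K$. Choose $g\in\mathcal K$ to maximize the measure of
$$S=\{x\in[0,1]^s:g(x)=W(x)\}.$$
This can be done measurably, since $\mathcal K$ is compact in the uniform norm and $|S|$ is upper semicontinuous in $(g,W)$.

Let $\chi_0$ be a smooth cutoff that is supported in the unit cube and equals one on $[1/4,3/4]^s$. Apply the Lusin property to $v=\chi_0W$ with $t=cK$, and compare $g$ with $\chi_0\tilde v\in\mathcal K$. Markov's inequality gives
$$\mathbb P(|S|\ge2^{-s-1})\ge1-C/K^2. \tag{9}$$
Fix $K$ so that this probability is at least $1/2$. This choice does not depend on $u$.

*Step 2: The signal.* Let $k(t)=\operatorname{sgn}(t)\min(1,u/|t|)$, with $\operatorname{sgn}(0)=1$. On $\Omega=[0,1]^s\times[-2K,2K]$ define
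$$\zeta(x,t)=\begin{cases}k(g(x)-t),&x\in S,\\ \dfrac u{3K}\operatorname{sgn}(g(x)-t),&x\notin S.\end{cases}$$
Then $\zeta$ has the sign of $g(x)-t$, and
$$\frac u{3K}\le|\zeta|\le1,\qquad\int_\Omega|\zeta|\ge2uL|S|. \tag{10}$$
Let $(W',g',S',\zeta')$ be an independent copy. We claim that there are a random variable $U\ge0$ and a constant $C_1\ge1$ with
$$\langle\zeta,\zeta'\rangle:=\int_\Omega\zeta\zeta'\le u^2U,\qquad\mathbb EU^m\le m!\,(C_1\Gamma)^m\quad(m\ge1). \tag{11}$$
Fix $x$, put $D=|g(x)-g'(x)|\le2K$, and consider the integral over $t$.

Suppose first that $x\in S\cap S'$. The product $k(g(x)-t)k(g'(x)-t)$ is positive for $|t|>2K$, so we may extend the integral to $\mathbf R$. For $D\le2u$ it is at most $\int k^2=4u$. For $D>2u$ we subtract the principal value of $\int u^2/(t(t-D))\,dt$, which is zero. Only the intervals of radius $u$ about $0$ and $D$ remain, and they contribute equally. Thus
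$$\int_{\mathbf R}k(t)k(t-D)\,dt=4u\int_0^u\frac{u-t}{D^2-t^2}\,dt\le\frac{2u^3}{D^2-u^2}.$$
In both cases the integral is at most $20u^2p_u(W(x)-W'(x))$.

Suppose next that $x\in S\setminus S'$. The interval $|t-g(x)|<D/2$ lies in $[-2K,2K]$. It contributes zero, because $\zeta'$ is constant there and $k$ is odd. The rest contributes at most $2u^2\log_+(6K/|W(x)-g'(x)|)$. The case $x\in S'\setminus S$ is symmetric. If $x\notin S\cup S'$, the integral is at most $u^2$.

So the first part of (11) holds with
$$U=1+\int_{[0,1]^s}\Big(20\,p_u(W-W')+2\log_+\frac{6K}{|W-g'|}+2\log_+\frac{6K}{|W'-g|}\Big)dx .$$
The variable $W(x)$ is independent of $g'$ and has a density bounded by $C\sqrt L$. Hence each logarithm exceeds $t>0$ with probability at most $C\sqrt L\,e^{-t}$, and its $L^m$ norm is at most $C(m+\log L)\le Cm\Gamma$. Theorem 4 and Minkowski's inequality give $\|U\|_m\le Cm\Gamma$. This proves (11).

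*Step 3: The prior.* Suppose $u\ge n^{-1/2}$. Let $M$ be the smallest integer with $M^s\ge u\sqrt{2C_1n\Gamma}$. Then
$$u\sqrt n\le M^s\le Cu\sqrt{n\Gamma}. \tag{12}$$
Divide $[0,1]^s$ into $M^s$ cubes $Q=x_Q+M^{-1}[0,1]^s$, and give each an independent copy $(g_Q,\zeta_Q)$ of $(g,\zeta)$. With $w=bM^{-s}/K$ set
$$f(x)=f_0(x)+w\sum_Qg_Q(M(x-x_Q)).$$
Then $\|f-f_0\|_{s,\infty}\le b$, so $G_f\in\mathcal G$. On the band $\Omega_Q=\{(x,z):x\in Q,\ |z-f_0(x)|\le2Kw\}$, which lies in $[0,1]^d$, put
$$\eta(x,z)=\zeta_Q\big(M(x-x_Q),\,(z-f_0(x))/w\big).$$
Outside the bands put $\eta(x,z)=\operatorname{sgn}(f_0(x)-z)$. This defines a law in $\mathcal P$ with $G^*=G_f$. The change of variables from $\Omega$ to $\Omega_Q$ has Jacobian $v=bM^{-2s}/K$, and by the choice of $M$,
$$nvu^2\le1/(2C_1\Gamma). \tag{13}$$

*Step 4: The Bayes risk.* Fix an estimator $\hat G$ and a cube $Q$. Condition on the signals in all other cubes, and write $\zeta=\zeta_Q$. Let $\mathbb P_0$ be the law of the sample when $\eta$ is replaced by zero on $\Omega_Q$. The likelihood ratio with respect to $\mathbb P_0$ is
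$$\mathcal L_\zeta=\prod_{i=1}^n\big(1+Y_i\,\eta(X_i)1_{\Omega_Q}(X_i)\big),$$
and it satisfies $\mathbb E_0\mathcal L_\zeta\mathcal L_{\zeta'}=(1+v\langle\zeta,\zeta'\rangle)^n$.

Let $\psi$ be the function $2\cdot1_{\hat G}-1$ on $\Omega_Q$, written in the coordinates of $\Omega$. The contribution of $\Omega_Q$ to $\mathcal E(\hat G)$ is
$$\frac v2\Big(\int_\Omega|\zeta|-\langle\zeta,\psi\rangle\Big). \tag{14}$$
Under the joint law of signal and sample, the Cauchy–Schwarz inequality gives
$$\begin{aligned}\big(\mathbb E\langle\zeta,\psi\rangle\big)^2&=\big(\mathbb E_0\langle\mathbb E_\zeta[\mathcal L_\zeta\,\zeta],\psi\rangle\big)^2\\&\le4K\,\mathbb E\big[\langle\zeta,\zeta'\rangle(1+v\langle\zeta,\zeta'\rangle)^n\big]\\&\le4Ku^2\,\mathbb E\big[Ue^{nvu^2U}\big]\\&\le4Ku^2C_1\Gamma\sum_{m\ge0}(m+1)2^{-m}\le Cu^2L .\end{aligned}$$
Here we used $1+v\langle\zeta,\zeta'\rangle\ge0$, (11), (13) and $\Gamma\le L$.

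On the other hand, $\mathbb E\int_\Omega|\zeta|\ge cuL$ by (9) and (10). So if $u_0$ is small enough, the mean of (14) is at least $cvuL$. Summing over the cubes and using (12), we find that for $n^{-1/2}\le u\le u_0$ every estimator has Bayes risk at least
$$cM^{-s}uL\ge\frac{cL}{\sqrt{n\Gamma}}=\frac{c\,(\log(1/u))^\kappa}{\sqrt n}. \tag{15}$$

*Step 5: The margin conditions.* For (a) take $u=3K\max(h,n^{-1/2})$. By (10) the prior is supported in $\mathcal M_h$.

For (b) take $u=3Kn^{-1/(2+2\alpha)}$. The probability of $|\eta(X)|\le t$ is zero for $t<u/(3K)$. For $u/(3K)\le t<1$ it is at most the total volume of the bands. By (12), this volume is
$$4bM^{-s}\le\frac1{u\sqrt n}\le\Big(\frac u{3K}\Big)^\alpha\le t^\alpha .$$
So the prior is supported in $\mathcal T_\alpha$. In both cases (15) proves the claim if $u\le u_0$.

If $u>u_0$, the logarithmic factor in the claim is bounded, and the classical bound $cn^{-1/2}$ for noiseless labels suffices [cf. Korostelev and Tsybakov (1993)]. To obtain it, let $M$ be the smallest integer with $M^{2s}\ge n$. Let each $g_Q$ be independently either zero or a fixed nonzero bump in $\mathcal K$ with values in $[0,1]$, with equal probabilities. Put $\eta=2\cdot1_{G_f}-1$, which satisfies both margin conditions. In each cube the region between the two possible boundaries has volume between $c/n$ and $1/(8n)$. With probability at least $7/8$ it contains no observation, and then any estimator misclassifies half of it on average. The Bayes risk is thus at least $cM^s/n\ge cn^{-1/2}$. $\square$

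PROOF OF THEOREM 3. Put $r=an^{-1/2}(\log n)^{3/4}$, and reject when the statistic exceeds $r/2$. Under $\eta=0$ the statistic is $O_P(n^{-1/2}(\log n)^{3/4})$ by (3), applied with any fixed $G^*\in\mathcal G$. Under an alternative, the term $G=G^*$ has mean at least $r$ and variance at most $1/n$. This proves the first assertion.

For the second, choose $K$ so that the probability in (9) is at least $1-\delta/2$. Constants may now depend on $\delta$. Use the prior of Step 3 with $M=1$ and $u=\tau n^{-1/2}(\log n)^{-1/4}$, but set $\eta=0$ outside the band. For large $n$ we have $\frac12\log n\le L\le\log n$, and so $nvu^2\Gamma\le\tau^2$. For small $\tau$, (11) gives
$$\mathbb E_0(\mathbb E_\zeta\mathcal L_\zeta)^2\le\mathbb Ee^{nvu^2U}\le(1-C_1\tau^2)^{-1}.$$
Fix $\tau$ so small that the mixture is within total variation distance $\delta/2$ of the null law. By (9) and (10), with prior probability at least $1-\delta/2$,
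$$\mathbb E|\eta(X)|\ge cvuL\ge a_1n^{-1/2}(\log n)^{3/4}$$
for some $a_1>0$. Hence for $a\le a_1$ the worst-case error probabilities of any test sum to at least $1-\delta$. $\square$
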